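\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\op}[1]{\mathsf{#1}}
\newcommand{\qp}{\mathrm{qp}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Cusp}{Cusp}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Quasi-polynomial quantum Fourier transforms\\ over finite symplectic and Clifford groups}
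\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=\Sp_{2n}(\FF_q)$, for a fixed odd prime power $q$.
The Theta correspondence gives $G$, and with it the Clifford group, an analogue of Schur--Weyl duality.
So far this analogue has had no algorithmic side: the smallest known quantum circuits for the Fourier transform over $G$, due to Moore, Rockmore and Russell, are exponential in $n$.
Here, we construct circuits of size $2^{\mathrm{polylog}(n/\varepsilon)}$ that implement the transform with error at most $\varepsilon$ on every group element.
The construction avoids summing over the cosets of a subgroup.
Instead, it tensors an unknown representation with powers of the oscillator representation and repeatedly halves the rank of a weight vector, until a Whittaker vector remains.
Each step calls only a group of about half the rank.
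The same bound follows for the Fourier transform over the Clifford group, and for splitting the $t$-th tensor power of the oscillator representation, on average over the input, when $t\geq 2n$.
\end{abstract}

\section{Introduction and summary of results}

The symplectic group $G=\Sp_{2n}(\FF_q)$, with $q$ odd, acts on $n$ qudits through the \emph{oscillator representation} $\mu$.
Together with the Weyl operators, this action generates the \emph{Clifford group}.
The decomposition of $\mu^{\otimes t}$ under $G$ and a commuting orthogonal group is the \emph{Theta correspondence}.
It plays the role for the Clifford group that Schur--Weyl duality plays for the unitary group \cite{GNW}.
For $t\leq n$, Gurevich and Howe \cite{GH} described the components of maximal \emph{rank}, and Montealegre-Mora and Gross \cite{MG} showed that quantum codes carry all the others.
The multiplicities are now known for all $t$ and $n$ \cite{Pan,MQZ}; see \cite{Aub} for a survey.

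Schur--Weyl duality owes much of its usefulness in quantum information to the fact that a quantum computer can carry it out \cite{Bea,BCH}.
We ask whether the same is true for the representation theory of $G$.
The basic operation is the \emph{quantum Fourier transform}
\begin{equation}\label{eq:qft}
  \op F\ket g=\sum_{\lambda\in\Irr G}\sqrt{\frac{d_\lambda}{|G|}}\;\sum_{i,j=1}^{d_\lambda}\lambda(g)_{ij}\,\ket{\lambda,i,j},
\end{equation}
which depends on a choice of a label and an orthonormal basis for each irreducible representation (\emph{irrep}).
With it, one can extract the irreducible factor from any representation that has efficient circuits \cite{Har}.
The best bound known to us is the following.

\begin{theorem}[\cite{MRR}]
The Fourier transform over a finite group of Lie type of rank $n$ over $\FF_q$ has quantum circuits of size $q^{O(n)}$.
\end{theorem}

The method behind it pays for the largest index in a chain of subgroups, and every proper subgroup of $G$ has exponential index.
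Childs and van Dam \cite{CvD} list the classical groups among the important groups without a known efficient transform.
Recently, Bruinsma \emph{et al.}\ \cite{BPSGO} settled the case of $\GL_2(\FF_q)$ with growing $q$.
For growing rank, they record $q^{O(n)}$ as the state of the art.
Our main result replaces this exponential by a quasi-polynomial.

\begin{theorem}[Main Theorem]\label{thm:main}
Fix an odd prime power $q$.
For all $n\geq2$ and $0<\varepsilon<1/2$, there are labels and bases for the irreps of $G=\Sp_{2n}(\FF_q)$, and a quantum circuit $\op C$ of size $2^{(\log(n/\varepsilon))^{O(1)}}$, such that
\[
  \big\|\,\op C\ket g\ket0-(\op F\ket g)\ket0\,\big\|\leq\varepsilon\qquad\text{for every }g\in G.
\]
Moreover, there are subspaces $\lambda^\flat\subset\lambda$ with $\sum_\lambda d_\lambda\dim\lambda^\flat\geq(1-\varepsilon)|G|$ such that the same bound holds for every unit vector whose transform lies in $\bigoplus_\lambda\lambda^\flat\otimes\overline{\lambda^\flat}$.
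\end{theorem}

The labels are Lusztig's (Sec.~\ref{sec:labels}).
We do not obtain an operator norm bound on all of $\CC[G]$: a subspace of relative dimension $O(\varepsilon)$ is left out.
Some data are hard-wired into the circuit, namely presentations of finite fields and of their multiplicative groups, tables for groups of quasi-polynomial order, and one random sample.

Key to the proof is a primitive that involves neither labels nor bases.
Given two representations, it exchanges their irreducible factors and leaves their multiplicity spaces in place.
It works for irreps that are \emph{$s$-generic} (Definition~\ref{def:generic}).
For $s=0$ this means having a Whittaker model.
For $s=O(\log(n/\varepsilon))$ it holds outside a set of Plancherel measure $\varepsilon$.

\begin{theorem}[Exchange Theorem]\label{thm:exchange}
Let $n\geq 2$ and $s\geq0$.
Given controlled access to two representations $W_1,W_2$ of $G$, a circuit of size $2^{O(\log^3n+s^2\log^2n)}\log(1/\varepsilon)$ computes an operator $\op S_f$ on $W_1\otimes W_2$ of the following form.
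It vanishes on $\lambda\otimes\lambda'$ for $\lambda\neq\lambda'$, and equals $f(\lambda)$ times the swap on $\lambda\otimes\lambda$.
Here $f(\lambda)\in[-1,1]$, and $f(\lambda)\geq1-\varepsilon$ for every $s$-generic $\lambda$.
\end{theorem}

The Main Theorem extends to the Clifford group (Corollary~\ref{cor:clifford}).
It also makes the symplectic side of the Theta correspondence algorithmic for $t\geq2n$ (Corollary~\ref{cor:theta}).

Several ingredients come from elsewhere.
Ranks of weights are due to Gurevich and Howe \cite{GH}.
Lemma~\ref{lem:affine} is a circuit version of the theory of the mirabolic subgroup \cite{BZ}.
Passing from $W\otimes\mu$ to a Whittaker vector is a finite analogue of the unfolding of Rankin--Selberg integrals \cite{GPR}, and Lemma~\ref{lem:halving} uses root exchange as in \cite{GRS}.
The idea of deducing multiplicity one over $\FF_q$ from the $p$-adic case is taken from \cite{GGP}.
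Howe duality has recently been used in a different way for Fourier transforms over compact Lie groups \cite{SH}.

Section~\ref{sec:background} collects the tools, Sec.~\ref{sec:main} proves both theorems, and Sec.~\ref{sec:clifford} derives the corollaries.
Three supporting arguments are in the appendix.

\section{Technical background}\label{sec:background}

\subsection{General notation}

Implied constants may depend on $q$.
The symbol $\qp$ stands for any quantity bounded by $2^{(\log(n/\varepsilon))^{O(1)}}$.
We fix a non-trivial additive character $\omega$ of $\FF_q$ and write $G_n=\Sp_{2n}(\FF_q)$ and $\GL_r=\GL_r(\FF_q)$.
Representations are unitary.
The $\psi$-eigenspace of a subgroup $K$ on $Z$ is $Z^{K,\psi}$, and $[Z]$ is the orthogonal projection onto a subspace $Z$.
The \emph{Plancherel measure} is $\Pl(\lambda)=d_\lambda^2/|G|$.
By \cite[Sec.~5]{LMT},
\begin{equation}\label{eq:degree}
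  d_\lambda=O(n\,q^{n^2})\qquad\text{for all }\lambda\in\Irr G_n.
\end{equation}

We identify $\CC[G]$ with $\bigoplus_\lambda\lambda\otimes\bar\lambda$ by Eq.~\eqref{eq:qft}.
Left and right translations then act on the two factors.
The \emph{character state} $\ket{\chi_\lambda}=|G|^{-1/2}\sum_g\overline{\chi_\lambda(g)}\ket g$ becomes the maximally entangled vector $\Phi_\lambda\in\lambda\otimes\bar\lambda$.

\subsection{Circuits and the exchange operator}\label{sec:circuits}

A \emph{$G$-circuit} acts on ancilla qubits and on one or two unspecified representations $W$.
It consists of two-qubit gates on the ancillas and of \emph{queries} $\ket g\otimes w\mapsto\ket g\otimes g^{\pm1}w$.
Its size counts both.
It \emph{computes} the contraction obtained by starting some ancillas in $\ket0$ and projecting some onto $\ket0$ at the end.
Such an operator is a matrix over the group algebra, so it preserves subrepresentations.
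Products, adjoints and averages of computed operators are again computed.

We use \emph{singular value amplification} \cite{GSLW}.
With $k=O(\delta^{-1}\log\varepsilon^{-1})$ uses of a computed operator, one can apply to its singular values an odd real polynomial that is bounded by $1$ on $[-1,1]$ and at least $1-\varepsilon$ on $[\delta,1]$.
An error $\varepsilon'$ in the operator causes an error $O(k\sqrt{\varepsilon'})$ in the result.

An \emph{operation} is a map $\rho\mapsto\tr_{\mathcal R}\op K\rho\op K^\dagger$, where $\op K:W\to W\otimes\mathcal A\otimes\mathcal R$ is computed and $\mathcal A,\mathcal R$ are ancillas.
Thus an operation may apply random group elements, measure, reject outcomes, and discard registers.
Its output is not renormalized.
Operations preserve operator inequalities.

The following routines have polynomial size and will be used freely:
enumerating the matrix groups and coset spaces below by linear algebra;
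measuring the character of an elementary abelian subgroup;
applying $\mu$ and the Weyl operators;
querying an induced representation through one query to the inducing one;
and factoring polynomials in fixed characteristic.
We also need the normalized indicator $\ket c$ of the conjugacy class $c$ of an element $t$.
To prepare it, start from $\sum_x\ket x\ket{xtx^{-1}}$ and compute some conjugating element $x_0$ from the second register.
Then $x_0^{-1}x$ is in uniform superposition over the centralizer and can be erased.

Generalized phase estimation \cite{Har} uses the isometry $\op Pv=|G|^{-1/2}\sum_g\ket g\otimes g^{-1}v$.
By Schur orthogonality, $\op Pv=d_\lambda^{-1/2}\sum_jv\otimes\bar e_j\otimes e_j$ for $v\in\lambda$, where $(e_j)$ is an orthonormal basis.
Applying $\op S_f$ to the left regular representation and $W$ therefore gives
\begin{equation}\label{eq:copy}
  \op S_f\op Pv=f(\lambda)\,\ket{\chi_\lambda}\otimes v\qquad(v\in\lambda).
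\end{equation}

Exchange operators come from operations that lower the entropy of an irrep.

\begin{lemma}\label{lem:purity}
Suppose an operation maps $[\lambda]/d_\lambda$ to the operator $\rho_\lambda$ on $\lambda\otimes\mathcal A$.
Then four uses of its circuit, and polynomially many further steps, compute $\op S_f$ with $f(\lambda)=\tr\rho_\lambda^2$.
\end{lemma}

\begin{proof}
Let $X=(\op K\otimes\op K)^\dagger\,\mathrm{swap}_{\mathcal R}\,(\op K\otimes\op K)$, and average $(h\otimes g)^{-1}X(g\otimes h)$ over $g,h\in G$.
By Schur's lemma, the average vanishes on $\lambda\otimes\lambda'$ for $\lambda\neq\lambda'$.
On $\lambda\otimes\lambda$ it is the swap times $d_\lambda^{-2}\tr(X\,\mathrm{swap}_\lambda)$.
Moving $\mathrm{swap}_\lambda$ through $\op K\otimes\op K$ turns it into the swap of $\lambda\otimes\mathcal A\otimes\mathcal R$.
The two swaps of $\mathcal R$ cancel, which leaves $\tr\rho_\lambda^2$.
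\end{proof}

Amplification with an odd polynomial $p$ turns $\op S_f$ into $\op S_{p\circ f}$.

\subsection{The oscillator representation}

Let $G=\Sp(V)$ and $V=Y\oplus V_0\oplus Y^*$, where $Y$ is isotropic of dimension $r$ and $\dim V_0=2s$.
The stabilizer of $Y$ is $P=MN$, with $M=\GL(Y)\times G_s$.
The unipotent radical $N$ has center $\mathrm{Sym}^2Y$, and the quotient by the center is $Y\otimes V_0$.

Let $E=\FF_q^h$ carry the standard symmetric form.
The oscillator representation $\mu_E=\mu_{E\otimes V}$ restricts to $\mu^{\otimes h}$ on $G$ \cite{MG}.
It extends to $G\ltimes\mathrm{Heis}(E\otimes V)$.
This group also acts on $W\otimes\mu_E$, with the Heisenberg group acting on the second factor only.
We use the mixed model $\mu_E=L^2(\Hom(Y,E))\otimes\mu_{E\otimes V_0}$ \cite{Ger,MVW}, which has these properties:
\begin{enumerate}
\item[(O1)] An element $x$ of the abelian subgroup $\Hom(E,Y)=E\otimes Y$ of the Heisenberg group multiplies $\delta_\varphi$ by $\omega(\tr\varphi x)$.
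\item[(O2)] An element $g\in\GL(Y)$ maps $\delta_\varphi$ to $\delta_{\varphi g^{-1}}$ times the quadratic character of $\det g$. The group $G_s$ acts on the second factor.
\item[(O3)] The group $N$ acts on $\delta_\varphi\otimes\mu_{E\otimes V_0}$ through the homomorphism $N\to\mathrm{Heis}(E\otimes V_0)$ induced by $\varphi$. Its center acts by the character $\xi_\varphi$ given by a fixed non-zero multiple of the form $\varphi^T\varphi$. For $\varphi=0$, the action of $N$ is trivial.
\end{enumerate}

\subsection{Affine groups and Whittaker vectors}

Assume $r=kh$.
Write $Y=F_1\oplus\dots\oplus F_k$ and $E=F_{k+1}$, where each block $F_i$ is a copy of $\FF_q^h$.
Let
\[
  A_{k,h}=\GL(Y)\ltimes\Hom(E,Y)\subset\GL(Y\oplus E).
\]
Its block upper unitriangular subgroup $U_{k,h}$ has the character $\psi(u)=\omega\big(\sum_{i\leq k}\tr u_{i,i+1}\big)$.
Set $\varrho_{k,h}=\Ind_{U_{k,h}}^{A_{k,h}}\psi$.
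Since $U_{k,h}\cap\GL(Y)=U_{k-1,h}$,
\begin{equation}\label{eq:restriction}
  \varrho_{k,h}|_{\GL(Y)}=\Ind_{U_{k-1,h}}^{\GL(Y)}\psi.
\end{equation}

\begin{lemma}\label{lem:affine}
Let $Z$ be a representation of $A=A_{k,h}$, and abbreviate $U=U_{k,h}$, $\varrho=\varrho_{k,h}$.
\begin{enumerate}
\item The representation $\varrho$ is irreducible. The $\varrho$-isotypic part of $Z$ is the orthogonal sum of the spaces $aZ^{U,\psi}$, $a\in A/U$. An $A$-circuit of polynomial size computes the map $\op D:az\mapsto\ket a\otimes z$ onto $\varrho\otimes Z^{U,\psi}$, extended by zero on the other isotypic parts.
\item Let $U'\subset A$ be an efficiently enumerable subgroup with $|U'|=|U|$. Let $\psi'$ be an efficiently computable character of $U'$ that agrees with $\psi$ on $U\cap U'$. Then an operation of polynomial size maps $Z^{U,\psi}$ unitarily onto $Z^{U',\psi'}$.
\end{enumerate}
\end{lemma}

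\begin{proof}
The characters of $\Hom(E,Y)$ are indexed by $\varphi\in\Hom(Y,E)$, and $\psi$ restricts to the projection $\varphi_0$ onto $F_k$.
The group $\GL(Y)$ is transitive on the surjective $\varphi$, and the stabilizer of $\varphi_0$ is $A_{k-1,h}$.
So read $\varphi$ coherently, reject unless it is surjective, move it to $\varphi_0$, and continue with $A_{k-1,h}$.
The $k$ outcomes determine the coset $aU$.
This gives orthogonality and the circuit.
For $Z=\varrho$, orthogonality forces $\dim\varrho^{U,\psi}\leq1$, so $\varrho$ is irreducible.

In the second part, Mackey's formula gives a non-zero intertwiner from $\varrho$ to $\Ind_{U'}^A\psi'$.
The dimensions agree, so the two are isomorphic.
Hence $\op D$ maps $Z^{U',\psi'}$ unitarily onto $w'\otimes Z^{U,\psi}$, for a unit vector $w'$ independent of $Z$.
We obtain $w'$ by applying $\op D$ to $\sum_{u\in U'}\overline{\psi'(u)}\ket u\in\CC[A]$.
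The operation is $z\mapsto\op D^\dagger(w'\otimes z)$.
\end{proof}

By (O1), $A_{k,h}$ is a subgroup of $G\ltimes\mathrm{Heis}(E\otimes V)$, and it normalizes $N$.
Extend $\psi$ trivially to $N$.

\begin{definition}\label{def:generic}
Set $\Wh_h(W)=(W\otimes\mu_E)^{NU_{k,h},\psi}$. This is a representation of $G_s$.
An irrep $\lambda$ of $G_n$ is \emph{$s$-generic} if $n\leq s$, or if $\Wh_1(\lambda)\neq0$ for $r=n-s$.
\end{definition}

For $s=0$, the elements of $\Wh_h(W)$ have the form $w\otimes\delta_{\varphi_0}$, where $w$ carries an $N$-weight of rank $h$ in the sense of \cite{GH,MG}.
For $r=0$, the definition reads $\Wh_h(W)=W\otimes\mu_E$.

Harish-Chandra induction does not depend on the choice of a parabolic with a given Levi factor, and we denote it simply by $\Ind$.

\begin{lemma}\label{lem:heredity}
Enlarge $V$ to $V^+=(Y'\oplus Y'^*)\oplus V$ and $Y$ to $Y'\oplus Y$, where $Y'$ consists of $k'\geq1$ blocks placed before those of $Y$.
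For representations $\tau$ of $\GL(Y')$ and $W$ of $\Sp(V)$,
\[
  \dim\Wh_h\big(\Ind(\tau\otimes W)\big)\geq\dim\tau^{U_{k'-1,h},\psi}\cdot\dim\Wh_h(W).
\]
\end{lemma}

\begin{proof}
Induce from the stabilizer $\bar P$ of $Y'^*$.
After tensoring with $\mu_{E\otimes V^+}$, the representation is induced from $\bar P\ltimes\mathrm{Heis}(E\otimes V^+)$.
The intersection of this group with the enlarged $NU$ is generated by $U_{k'-1,h}$, $\Hom(E,Y')$ and the original $NU$.
Let $\varphi\in\Hom(Y',E)$ describe the restriction of $\psi$ to $\Hom(E,Y')$.
The intersection acts by $\psi$ on $\tau^{U_{k'-1,h},\psi}\otimes\delta_\varphi\otimes\Wh_h(W)$.
Now apply Mackey's formula to the trivial double coset.
\end{proof}

\begin{lemma}\label{lem:most}
The irreps of $G_n$ that are not $s$-generic have Plancherel measure at most $n^{O(1)}q^{-s}$.
\end{lemma}

The proof is a second moment computation, given in Appendix~\ref{app:most}.

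\subsection{Cuspidal representations}\label{sec:cuspidal}

The cuspidal irreps $\pi$ of $\GL_r$ correspond to the Frobenius orbits of length $r$ of characters $\theta$ of $\FF_{q^r}^\times$ \cite{Gre}.
They all have degree $d_\pi=\prod_{i<r}(q^i-1)$.
If $t$ generates the field $\FF_{q^r}$, then $\chi_\pi(t)=(-1)^{r-1}\sum_{i=0}^{r-1}\theta(t^{q^i})$.
For $r=kb$, Gorodetsky and Hazan \cite[Thm.~2]{GoH} computed
\begin{equation}\label{eq:m}
  m_{k,b}:=\dim\pi^{U_{k-1,b},\psi}=q^{(k-1)\binom b2}\prod_{i<b}(q^i-1)\geq\tfrac12\,q^{k\binom b2}.
\end{equation}
The case $b=1$ and Lemma~\ref{lem:affine} show that $\pi$ restricts to $\varrho_{r-1,1}$ on $A_{r-1,1}$.

Let $\Cusp_r$ be the set of cuspidal $\pi$ with $\pi\not\simeq\bar\pi$.
Set $r_0=s+c_0$, where $c_0$ is a sufficiently large constant, and let $r\geq r_0$.
Then $|\Cusp_r|\geq q^r/2r$.
For $\pi\in\Cusp_r$ and $\sigma_0\in\Irr G_s$, write
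\begin{equation}\label{eq:sigma}
  \nu=\pi\otimes\sigma_0,\qquad\nu'=\bar\pi\otimes\sigma_0,\qquad\sigma=\Ind\nu.
\end{equation}
As $r>s$ and $\pi$ is cuspidal, only the two double cosets normalizing $M$ contribute to Mackey's formula for $\sigma^N$.
Thus $\sigma^N=\nu\oplus\nu'$, and $\sigma\simeq\Ind\nu'$ is irreducible.
Lemma~\ref{lem:heredity} gives
\begin{equation}\label{eq:whsigma}
  \dim\Wh_b(\sigma)\geq m_{k,b}\,d_{\sigma_0}\,q^{bs}\qquad(r=kb).
\end{equation}
In particular, $\sigma$ is $s$-generic.

To choose bases, we will need two multiplicity one statements, proved in Appendix~\ref{app:one}.

\begin{lemma}\label{lem:one}
Let $\lambda\in\Irr G_n$.
\begin{enumerate}
\item If $\lambda$ is cuspidal and $n-s\geq r_0$, then $\Wh_1(\lambda)$ is multiplicity-free under $G_s$.
\item If $\lambda$ is not cuspidal, then it occurs exactly once in some $\Ind(\tau\otimes\lambda')$, where $\tau$ is a cuspidal irrep of $\GL_d$, $d\geq1$, and $\lambda'\in\Irr G_{n-d}$.
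\end{enumerate}
\end{lemma}

\section{The construction of the Fourier transform}\label{sec:main}

\subsection{Informal outline of the main proof}

For this outline, take $s=0$ and let $n$ be a power of two.
By Lemma~\ref{lem:purity}, we want to steer the maximally mixed state of an unknown irrep $\lambda$ to a single vector, with probability $1/\qp$.
The target is the Whittaker vector, whose initial weight is about $q^{-n^2}$.

One elementary move is available.
We can measure the character of an abelian subgroup and use the normalizer to move the outcome to a standard one.
This reaches $N$-weights of rank $n$.
It cannot go further, because the normalizer of $N$ preserves rank, while a Whittaker vector has rank one.

A second move changes the rank.
Suppose that exchange is already available for the subgroup $H=G_{n/2}$.
If the state lies in an irrep $\sigma=\Ind\pi$ of $H$, then Eq.~\eqref{eq:copy} yields $\ket{\chi_\sigma}$.
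Restricting this class function to the Levi subgroup yields $\ket{\chi_\pi}$, which provides invariant vectors for the unipotent radical of $H$.
These can then be swapped in.
Combining the two moves takes us from $\Wh_h$ to $\Wh_{h/2}$, and loses only a polynomial factor in probability.
After $\log_2n$ steps we arrive at $\Wh_1$.
The cost thus satisfies $c(n)\leq n^{O(\log n)}c(n/2)$.

Labels are read off from character states.
Typically these are, up to a small error, symmetrized characters of a torus.
Bases come from running the two moves once more while keeping their records.
For a cuspidal irrep, the records fill a register of nearly the right dimension.

\subsection{Proof of the Exchange Theorem}

We begin with the second move.
Set $\eta=1/(8|G_s|)$.

\begin{lemma}\label{lem:radon}
Let $H=G_{r+s}$ with $r\geq r_0$.
Suppose that $\op S_f$ is computed for $H$, with $f\geq1/2$ on the $s$-generic irreps.
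Then two uses of it, and polynomially many further steps, compute a map $\op R:W\to\CC[H/P]\otimes W$ with the following property.
For $\sigma$ as in Eq.~\eqref{eq:sigma} and $v\in\sigma$,
\[
  \op Rv=\sum_{x\in H/P}\ket x\otimes\big(c_\nu[\nu]+c_{\nu'}[\nu']\big)x^{-1}v,\qquad|c_\nu|,|c_{\nu'}|\geq\eta,
\]
where $\nu,\nu'$ are the two summands of $\sigma^N$.
Thus applying $\op R$ and discarding the coset maps $[\sigma]$ to an operator $\geq\eta^2|H/P|\,[\sigma^N]$.
\end{lemma}

\begin{proof}
Let $c$ range over the classes of $\GL_r$ whose characteristic polynomial is irreducible and not self-reciprocal.
For $t\in c$, let $\hat c$ be the $H$-class of $(t,1)\in M$.
The map $c\mapsto\hat c$ is two-to-one, so
\[
  \op J=2^{-1/2}\sum_c\big(\ket c\otimes\ket{1_{G_s}}\big)\bra{\hat c}\;:\;\CC[H]\to\CC[M]
\]
is a partial isometry.
It is computed in polynomial size by the routines of Sec.~\ref{sec:circuits}: factor the characteristic polynomial, undo the preparation of $\ket{\hat c}$, choose one of the two factors of degree $r$ in superposition, prepare $\ket c$, and erase the polynomial.
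Conjugating elements are found from cyclic vectors and dual bases.

The centralizers of $t$ and $(t,1)$ are $T=\FF_{q^r}^\times$ and $T\times G_s$.
The only isotropic $r$-spaces fixed by $(t,1)$ are $Y$ and $Y^*$.
Hence $\chi_\sigma(t,1)=d_{\sigma_0}\big(\chi_\pi(t)+\overline{\chi_\pi(t)}\big)$, and
\[
  a_\nu:=\bra{\chi_\nu}\op J\ket{\chi_\sigma}
  =\frac{d_{\sigma_0}^2}{\sqrt2\,|G_s|}\cdot\frac1{r|T|}\sum_t\chi_\pi(t)\big(\overline{\chi_\pi(t)}+\chi_\pi(t)\big).
\]
The sum omits $O(q^{r/2})$ elements of $T$.
By the formula for $\chi_\pi$ and orthogonality on $T$, the second factor is $1+O(rq^{-r/2})$.
So $|a_\nu|\geq1/(2|G_s|)$, and likewise for $\nu'$.

The circuit has four steps.
First apply Eq.~\eqref{eq:copy}, which gives $f(\sigma)\ket{\chi_\sigma}\otimes v$.
Second, apply $\op J$, which gives a combination of character states of $M$.
Third, view $\CC[M]$ as the identity coset of $\Ind_P^H\CC[M]=\CC[H/P]\otimes\CC[M]$, and apply $\op S_f$ to this representation and $W$.
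By Frobenius reciprocity, only the terms $\ket{\chi_\nu}$ and $\ket{\chi_{\nu'}}$ survive.
Write $v=\sum_xxv_x$ with $v_x=[\nu]x^{-1}v$, and let $(e_j)$ be an orthonormal basis of $\nu$.
The term belonging to $\nu$ is now
\[
  f(\sigma)^2a_\nu\sum_x\ket x\otimes d_\nu^{-1/2}\sum_jv_x\otimes\bar e_j\otimes e_j
  =f(\sigma)^2a_\nu\sum_x\ket x\otimes\op P_Mv_x,
\]
where $\op P_M$ is the phase estimation isometry of $M$.
Finally, apply $\op P_M^\dagger$.
\end{proof}

The next lemma reaches weights of full rank.

\begin{lemma}\label{lem:start}
Let $G=G_{r+s}$ and $E=\FF_q^r$.
An operation of polynomial size maps $[W]$ to $c\,[\Wh_r(W)]$, where $c=q^{rs}|\GL_r|/|O(E)|=\Omega(q^{r(r+1)/2+rs})$.
\end{lemma}

\begin{proof}
Here $k=1$, and $\varphi_0:Y\to E$ is an isomorphism.
Put $\xi=\xi_{\varphi_0}$.
Measure the character of $\mathrm{Sym}^2Y$ on $W$, reject unless it lies in the $\GL(Y)$-orbit of $\bar\xi$, and move it to $\bar\xi$.
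This yields $|\GL_r|/|O(E)|$ times the projection onto the eigenspace $W_{\bar\xi}$.
Adjoin $\delta_{\varphi_0}$ and the maximally mixed state on $\mu_{E\otimes V_0}$, which has dimension $q^{rs}$.
By (O3), $N$ now acts through $Y\otimes V_0$.
The Weyl operators of the last factor permute its $q^{2rs}$ eigenspaces transitively.
Measure the character and move it to the trivial one.
\end{proof}

The following lemma is the main step.

\begin{lemma}\label{lem:halving}
Let $G=G_{r+s}$, where $r=kh$, $h=2b$ and $r/2\geq r_0$.
One use of $\op R$ for $G_{r/2+s}$, and polynomially many further steps, give an operation that maps $[\Wh_h(W)]$ to an operator
\[
  \geq\frac{\eta^2}{4r}\,q^{b(s+r/2)}\,[\Wh_b(W)].
\]
\end{lemma}

\begin{proof}
Split each block into coordinate halves, $F_i=F_i^0\oplus F_i^1$.
This gives $Y=Y_0\oplus Y_1$ and $E=E_0\oplus E_1$.
Let $V_1=Y_1\oplus V_0\oplus Y_1^*$ and $H=\Sp(V_1)$.
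Let $N_0$ and $N_1$ be the unipotent radicals of the stabilizers of $Y_0$ in $G$ and of $Y_1$ in $H$.
Let $U_0,U_1$ be the copies of $U_{k,b}$ on $Y_0\oplus E_0$ and $Y_1\oplus E_1$.
We regard $B=\Hom(Y_1,Y_0)$ as a subgroup of $\GL(Y)$ by $\beta\mapsto1+\beta$.
Then $NB=N_0N_1$.

\emph{Step 1: separate the halves.}
Let $U'=U_0\,U_1\,B\,\Hom(E_1,Y_0)\subset A_{k,h}$.
Let $\psi'$ equal $\psi$ on $U_0$ and $U_1$, and be trivial on the other two factors.
Both $U'$ and $U_{k,h}$ have order $q^{2b^2k(k+1)}$, and the characters agree on the intersection.
Lemma~\ref{lem:affine} thus moves us to the projection onto $(W\otimes\mu_E)^{NU',\psi'}$.

Now $\mu_E=\mu_{E_0}\otimes L^2(\Hom(Y_0,E_1))\otimes\mu_{E_1\otimes V_1}$.
Invariance under $\Hom(E_1,Y_0)$ forces the middle factor to be $\delta_0$.
By (O2) and (O3), $N_0U_0$ then acts trivially on the last two factors.
Dropping $\delta_0$, the space is therefore
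\[
  (X\otimes\mu_{E_1\otimes V_1})^{N_1U_1,\psi},\qquad\text{where }X=(W\otimes\mu_{E_0})^{N_0U_0,\psi}.
\]
The group $H$ normalizes $N_0$ and commutes with $U_0$, so it acts on $X$.
The displayed space is $\Wh_b(X)$, formed with respect to $H$.

\emph{Step 2: discard one half.}
Discard $\mu_{E_1}$ and apply a random element of $H$.
By Schur's lemma, the result is the scalar $\dim\Wh_b(\sigma)/d_\sigma$ on the $\sigma$-isotypic part of $X$.
For a lower bound, keep only the $\sigma$ of Eq.~\eqref{eq:sigma} with $\pi\in\Cusp_{r/2}$.
They have degree $|H/P|\,d_\pi d_{\sigma_0}$, where $P$ is now the stabilizer of $Y_1$ in $H$.
Apply $\op R$ to the $H$-representation $W\otimes\mu_{E_0}$ and discard the coset.
By Eq.~\eqref{eq:whsigma} and Lemma~\ref{lem:radon}, the output is
\begin{equation}\label{eq:step2}
  \geq\eta^2\,q^{bs}\,\frac{m_{k,b}}{d_\pi}\,e.
\end{equation}
Here $e$ projects onto the part of $X^{N_1}$ on which $\GL(Y_1)$ acts by members of $\Cusp_{r/2}$.

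\emph{Step 3: merge the blocks.}
Order the blocks as $F_1^1,\dots,F_k^1,F_1^0,\dots,F_k^0,E_0$.
The resulting group $A_{2k,b}$ acts on $Z=(W\otimes\mu_{E_0})^N$, and $X^{N_1}=Z^{BU_0,\psi'}$.
So $e$ is the action on $Z$ of a projection in the group algebra of $A_{2k,b}$.
Apply $\op D$ and discard the factor $\varrho=\varrho_{2k,b}$.
This maps $e$ to $(\tr_\varrho e)\,[\Wh_b(W)]$, after a fixed permutation of the basis of $Y$.
We claim that
\begin{equation}\label{eq:trace}
  \tr_\varrho e\geq|\Cusp_{r/2}|\,d_\pi\,m_{k,b}.
\end{equation}

Let $L\subset\varrho$ be spanned by the $\GL(Y_1)$-translates of the $\psi$-eigenvector.
Then $L\simeq\Ind_{U_{k-1,b}}^{\GL(Y_1)}\psi$, which contains each cuspidal irrep $m_{k,b}$ times.
The group $U_0$ acts on $L$ by $\psi$.
The group $C=\Hom(F_2^0\oplus\dots\oplus F_{k+1}^0,Y_1)$ acts trivially on $L$, because $\psi$ is trivial on $C$ and $\GL(Y_1)$ normalizes $C$.

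Take $0\neq\beta\in B$, and let $i$ be maximal such that the component $\beta_i:Y_1\to F_i^0$ is non-zero.
For $\gamma\in\Hom(F_{i+1}^0,Y_1)$ we have $\gamma\beta=0$, and hence
\[
  (1+\beta)^{-1}(1+\gamma)(1+\beta)=(1-\beta\gamma)(1+\gamma)\in U_0C.
\]
So $1+\gamma$ acts on $(1+\beta)L$ by $\omega(-\tr\beta_i\gamma)$, which differs from $1$ for some $\gamma$.
Thus $(1+\beta)L$ is orthogonal to $L$, and averaging over $B$ is injective on $L$.
The averaging commutes with $\GL(Y_1)$ and $U_0$, so it embeds $L$ into $\varrho^{BU_0,\psi'}$.
This proves Eq.~\eqref{eq:trace}.

By Eqs.~\eqref{eq:step2}, \eqref{eq:trace} and \eqref{eq:m}, the total factor is at least
\[
  \eta^2q^{bs}\,|\Cusp_{kb}|\,m_{k,b}^2\geq\eta^2q^{bs}\cdot\frac{q^{kb}}r\cdot\frac{q^{kb(b-1)}}4=\frac{\eta^2}{4r}\,q^{b(s+r/2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Exchange Theorem]
If $n=O(s+1)$, the identity operation has $\tr\rho_\lambda^2=1/d_\lambda\geq q^{-O(s^2+1)}$.
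Lemma~\ref{lem:purity} and amplification then suffice.

Next let $n=r+s$, where $r\geq2r_0$ is a power of two.
Compose Lemma~\ref{lem:start} with Lemma~\ref{lem:halving} for $b=r/2,r/4,\dots,1$.
The exponents of $q$ add up to
\[
  \tfrac12r(r+1)+rs+(r-1)(s+\tfrac r2)=n^2-s^2-s.
\]
So the composite operation maps
\begin{equation}\label{eq:cooling}
  [W]\quad\text{to an operator}\quad\geq\delta\,q^{n^2}[\Wh_1(W)],\qquad\delta=2^{-O(\log^2r+s^2\log r)}.
\end{equation}
By Eq.~\eqref{eq:degree}, $\tr\rho_\lambda^2=\Omega(\delta^2/n^2)$ for every $s$-generic $\lambda$.
Apply Lemma~\ref{lem:purity} and amplify.
Let $c(r)$ be the size needed to reach $f\geq1/2$.
Each query of the smaller circuit costs at most one query to $W$ and polynomially many gates.
Hence $c(r)\leq(n/\delta)^{O(1)}c(r/2)$, which gives the stated bound.
No errors accumulate, since every level computes some $\op S_f$ exactly.

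For general $n$, choose $0\leq j<n$ such that $n+j-s$ is a power of two.
The Steinberg representation $\mathrm{St}$ of $\GL_j$ has dimension $q^{j(j-1)/2}$.
Inside the functions on the flag variety, it is generated by the $\psi$-eigenvector, which is a phase state on the big cell.
A random translate of this vector is maximally mixed on $\mathrm{St}$.
Adjoining it and a random coset turns $[\lambda]/d_\lambda$ into the maximally mixed state on $I=\Ind(\mathrm{St}\otimes\lambda)$.
We have $\dim I=O(nq^{(n+j)^2})$.
If $\lambda$ is $s$-generic, then $\Wh_1(I)\neq0$ by Lemma~\ref{lem:heredity}.
Apply the operation \eqref{eq:cooling} of $G_{n+j}$, count the adjoined registers as part of $\mathcal A$, and conclude as before.
\end{proof}

\subsection{Labels}\label{sec:labels}

We use Lusztig series and Lusztig induction $R_L^G$ as presented in \cite[Chs.~11--13]{DM}.
The semisimple parameter of $\lambda\in\Irr G_m$ has eigenvalues $1,z_1^{\pm1},\dots,z_m^{\pm1}$.
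We encode it by
\[
  Q_\lambda(x)=\prod_i(x-z_i-z_i^{-1})\in\FF_q[x].
\]
The group $G_d$ has cyclic maximal tori $T_d^\pm$ of order $q^d\mp1$.
The maps $t\mapsto t^q$ and $t\mapsto t^{-1}$ generate a group of order $2d$ acting on each of them.
For $d>1$, the prime polynomials of degree $d$ correspond to the free orbits of characters of the two tori.

For parameters $\kappa$ and $\ell$, let $\Lambda_m$ be the set of $\lambda\in\Irr G_m$ such that $Q_\lambda$ has at most $\kappa$ distinct prime factors, and no factor $p^a$ with $p$ prime, $a\geq2$ and $a\deg p>\ell$.

Fix a \emph{threshold} $\ell'\geq\ell$.
The prime factors of $Q_\lambda$ of degree above $\ell'$ are simple.
They determine a product $T$ of tori $T_d^\pm$ and a character $\theta$ of $T$.
The character is defined up to the group $\Gamma$ generated by the maps above and by permutations of equal factors, and its $\Gamma$-orbit is free.
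The remaining factors have total degree $m_0\leq\kappa\ell'$.
The centralizer of the parameter lies in the dual of the Levi subgroup $T\times G_{m_0}$.
By \cite[Thm.~13.25]{DM},
\begin{equation}\label{eq:label}
  \lambda=\pm R_{T\times G_{m_0}}^{G_m}(\theta\otimes\lambda_0)
\end{equation}
for a unique $\lambda_0\in\Irr G_{m_0}$, and distinct triples $(T,\Gamma\theta,\lambda_0)$ of this kind give distinct irreps.
The triple is the \emph{label} of $\lambda$, and $(T,\lambda_0)$ is its \emph{shape}.
The next two lemmas are proved in Appendix~\ref{app:labels}.

\begin{lemma}\label{lem:typical}
One can choose $\kappa,\ell=O(\log(n/\varepsilon))$ and $s=O(\kappa^2\ell^2)$ such that:
\begin{enumerate}
\item $\Pl(\Lambda_n)\geq1-\varepsilon$.
\item For $m\leq n$, every $\lambda\in\Lambda_m$ is $s$-generic and has $d_\lambda\geq q^{m^2}/\qp$.
\item If $\ell'\geq s$, then the $G_s$-representation $\Wh_1(\lambda)$ depends only on the shape of $\lambda$.
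\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:states}
For $m\leq n$, a circuit of size $2^{(\kappa\ell'\log n)^{O(1)}}$ computes a map $\op U$ from labels to $\CC[G_m]$ with
\[
  \big\|\op U\ket\lambda-\ket{\chi_\lambda}\big\|\leq\varepsilon':=n^{O(\kappa)}q^{-\ell'/4}\qquad(\lambda\in\Lambda_m).
\]
The same holds for the cuspidal irreps of $\GL_m$.
\end{lemma}

Take $\op S_f$ from the Exchange Theorem with accuracy $\varepsilon'$, and set $\op L=(\op U^\dagger\otimes1)\op S_f\op P$.
By Eq.~\eqref{eq:copy}, $\bra\lambda\op L$ acts on an arbitrary irrep $\lambda'$ as the scalar $f(\lambda')\bra\lambda\op U^\dagger\ket{\chi_{\lambda'}}$.
For $\lambda\in\Lambda_m$, it is therefore within $O(\varepsilon')$ of the $\lambda$-isotypic projection.
In other words, $\op L$ measures the label coherently.

\subsection{Proof of the Main Theorem}

Fix $\kappa,\ell,s$ as in Lemma~\ref{lem:typical}.
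The threshold $\ell'\geq s$ will be a sufficiently large power of $\log(n/\varepsilon)$.
Neither the losses in amplitude below nor the number of uses of $\op U$ depend on $\ell'$.
We may therefore choose $\ell'$ last, so that the errors caused by $\varepsilon'$ are negligible, and we suppress them.
There are only $\qp$ shapes.
We build a separate circuit for each shape, with $\theta$ as a control.

A \emph{frame of quality $\delta$} for $\lambda$ consists of a representation $\mathcal M$ with polynomial-size circuits, a single copy $\lambda\subset\mathcal M$, and a computed contraction $\op E:\CC^D\to\lambda$ with
\[
  \tr\op E^\dagger\op E\geq\delta\max(D,d_\lambda).
\]

\begin{lemma}\label{lem:frame}
Given its label, every $\lambda\in\Lambda_m$ with $m\leq n$ has a frame of quality $1/\qp$ and size $\qp$.
\end{lemma}

\begin{proof}
If $m\leq s+r_0$, the group has order $\qp$, and we use a brute-force circuit.

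We start with an observation.
Suppose a circuit with queries acts on an irrep $\lambda$ as $v\mapsto\op Kv\otimes w$, where $w\in\lambda$ is a fixed unit vector and $\op K:\lambda\to\CC^D$ satisfies $\tr\op K^\dagger\op K\geq\delta\max(D,d_\lambda)$.
Apply the circuit and its complex conjugate to the two sides of $\ket{\chi_\lambda}$, and project the two registers onto the maximally entangled vector.
This leaves $c\,w\otimes\bar w$ with $c\geq\delta$.
The adjoint circuit then computes $c\,\op K^\dagger:\CC^D\to\lambda\otimes\bar w$, a frame of quality $\delta^3$.
Taking the circuit $\op D$, we see that the cuspidal irreps of $\GL_d$ have frames of quality $1$.

\emph{Cuspidal $\lambda$.}
Let $r=m-s$, let $y$ be the last basis vector of $Y$, and let $Y_1$ be the span of the others.
Put $V_1=Y_1\oplus V_0\oplus Y_1^*$ and $H=\Sp(V_1)$.
Let $P$ be the stabilizer of $Y_1$ in $H$, with unipotent radical $N_1$.
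The stabilizer of $y$ in $G_m$ is $H\ltimes\mathrm{Heis}(V_1)$.
By the Stone--von Neumann theorem, the eigenspace on which the center of $\mathrm{Heis}(V_1)$ acts by $\bar\xi_{\varphi_0}$ factors as $\bar\mu_{V_1}\otimes X\subset\lambda$, where $X$ is a representation of $H$.
We move the first factor into a register by reading the character of a Lagrangian subgroup containing $Y_1$ and shifting it to the trivial one.
This also lets us query $X$: undo the move, apply $h\in H$, redo the move, and apply $\bar\mu_{V_1}(h)^{-1}$ to the register.

The $Y_1$-invariants of $\bar\mu_{V_1}$ are $\delta_0\otimes\bar\mu_{V_0}$, and $N_1$ fixes them.
Hence
\[
  X^{N_1}\simeq(\lambda\otimes\delta_{\varphi_0}\otimes\mu_{V_0})^N.
\]
This space carries commuting actions of $A_{r-1,1}\subset\GL(Y)$ and $G_s$.
The first is given by queries to $\lambda$, up to the sign in (O2).
The $\varrho_{r-1,1}$-isotypic part is $\varrho_{r-1,1}\otimes\Wh_1(\lambda)$.
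By Lemmas~\ref{lem:one} and \ref{lem:typical}, some $\sigma_0$, depending only on the shape, occurs exactly once in $\Wh_1(\lambda)$.

Now split off $\bar\mu_{V_1}$, apply $\op R$ to $X$, project onto the $N_1$-invariants, apply $\op D$, and apply a minimal projection of $\CC[G_s]$ belonging to $\sigma_0$.
What remains in $\lambda$ is a fixed vector.
The three registers have total dimension
\[
  D=q^{m-1}\,|H/P|\,\dim\varrho_{r-1,1}=\Theta(q^{m^2-s^2-s-1}),
\]
which is at least $d_\lambda/\qp$ by Eq.~\eqref{eq:degree}.
By Eq.~\eqref{eq:restriction}, each $\pi\in\Cusp_{r-1}$ occurs in $\varrho_{r-1,1}$, whose dimension is $(q^{r-1}-1)d_\pi$.
Lemma~\ref{lem:radon} thus gives
\[
  \tr\op K^\dagger\op K\geq q^{m-1}\,\eta^2|H/P|\,|\Cusp_{r-1}|\,d_\pi\geq\eta^2D/2r,
\]
and the observation applies.

\emph{General $\lambda$.}
We find $\tau$ and $\lambda'$ as in Lemma~\ref{lem:one} from the label, using transitivity of Lusztig induction.
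If $T$ has a factor $T_d^+$, its character defines a cuspidal $\tau$, and $\lambda=\Ind(\tau\otimes\lambda')$, where $\lambda'$ has the remaining label.
Otherwise, if $\lambda_0$ is not cuspidal, we apply Lemma~\ref{lem:one} to $\lambda_0$ and keep $\theta$.
The multiplicity remains one because the labelling \eqref{eq:label} is injective.
In the remaining case, $T$ is anisotropic and $\lambda_0$ is cuspidal.
Then $\lambda$ is cuspidal by the Mackey formula \cite{BM}.

Since $Q_{\lambda'}$ divides $Q_\lambda$, we have $\lambda'\in\Lambda_{m-d}$.
Take frames for $\tau$ and $\lambda'$, and apply their tensor product on every coset of $\Ind(\mathcal M_\tau\otimes\mathcal M_{\lambda'})$.
Then apply $\bra\lambda\op L$.
The image lies in the single copy of $\lambda$ in $\Ind(\tau\otimes\lambda')$.
By Schur's lemma, the projection onto this copy compresses on each coset to the scalar $d_\lambda/\dim\Ind(\tau\otimes\lambda')$.
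The quality drops by at most this factor, which is at least $1/\qp$ by Lemma~\ref{lem:typical} and Eq.~\eqref{eq:degree}.
There are at most $\kappa\ell$ steps, since each removes a prime factor of $Q_\lambda$.
\end{proof}

It remains to turn frames into orthonormal bases and to assemble the transform.

\begin{proof}[Proof of the Main Theorem]
Let $\lambda\in\Lambda_n$, put $d=d_\lambda$, and take a frame $\op E$ of quality $\delta=1/\qp$.
Padding with zeros, we may assume that $D\geq d$ is a power of two and that $u=\tr\op E^\dagger\op E/D\geq\delta/2$.
Let $X_1,\dots,X_k$ be independent copies of
\[
  X=\zeta\,\lambda(g)\,\op E\,\op W|_{\CC^d}:\CC^d\to\lambda,
\]
where $\zeta\in\{\pm1,\pm i\}$, $g\in G$ and the Pauli operator $\op W$ are uniformly random.
Then $\|X\|\leq1$.
The matrix $B=(ku)^{-1/2}\sum_iX_i$ has the same first and second moments as a matrix with independent complex Gaussian entries of variance $1/d$.

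Put $y(B)=\varepsilon d^{-1}\tr(\varepsilon^2+B^\dagger B)^{-1}$.
For the Gaussian matrix, integration by parts gives $1-\varepsilon\Ex y=\Ex y^2$, so $\Ex y\leq1$.
The function $y$ is the imaginary part of the normalized trace of the resolvent of $\left(\begin{smallmatrix}0&B\\B^\dagger&0\end{smallmatrix}\right)$ at $i\varepsilon$.
Its third derivative in a direction $X$ is therefore $O(\varepsilon^{-4}\|X\|^3)$.
Following Lindeberg, replace the $X_i$ by Gaussians one at a time.
This changes $\Ex y$ by $O(\varepsilon^{-4}u^{-3/2}k^{-1/2})$.
Hence $\Ex y(B)\leq2$ for some $k=\qp$.

The fraction of singular values of $B$ below $\varepsilon$ is at most $2\varepsilon y(B)$.
For each shape, fix a sample for which the average of this fraction over $\theta$ is at most $4\varepsilon$.
By Markov's inequality, it is at most $\sqrt\varepsilon$ outside a set of irreps of Plancherel measure $4\sqrt\varepsilon$.
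On that set, and outside $\Lambda_n$, put $\lambda^\flat=0$ and choose any missing labels and bases arbitrarily.

For all other $\lambda$, identify $\CC^d$ with $\lambda$ through a unitary polar factor of $B$.
This defines the basis.
Let $\lambda^\flat$ be the span of the singular vectors with singular value at least $\varepsilon$.
The average $k^{-1}\sum_iX_i=\sqrt{u/k}\,B$ is computed.
Amplifying it gives a contraction $\op T:\CC^d\to\lambda\subset\mathcal M$, of size $\qp$, that is within $\varepsilon$ of the identification on $\lambda^\flat$.

We now compute $\op F^\dagger$ on $\ket\lambda\otimes z$, for $z\in\lambda^\flat\otimes\overline{\lambda^\flat}$.
\begin{enumerate}
\item Apply $\op T\otimes\bar{\op T}$, which places $z$ in $\mathcal M\otimes\bar{\mathcal M}$.
\item Prepare $\ket{\chi_\lambda}=\Phi_\lambda$ in $\CC[G]$ from a copy of the label.
\item Apply $\op S_f$ to $\mathcal M$ and the left regular representation. Apply its complex conjugate to $\bar{\mathcal M}$ and the right one. Now $\CC[G]$ holds $z$, and $\mathcal M\otimes\bar{\mathcal M}$ holds $\Phi_\lambda$.
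\item Apply $(\op T\otimes\bar{\op T})^\dagger$ and project onto the maximally entangled vector of $\CC^d\otimes\CC^d$. This removes $\Phi_\lambda$, with amplitude $\tr\op T^\dagger\op T/d\geq1-O(\sqrt\varepsilon)$.
\item Erase the label by applying $\op L^\dagger$ to it and $\CC[G]$.
\end{enumerate}
The first four steps are controlled by the label, and the last preserves isotypic components.
So the errors for different $\lambda$ are orthogonal.
The computed contraction is thus within $O(\sqrt\varepsilon)$ of $\op F^\dagger$ on $\bigoplus_\lambda\lambda^\flat\otimes\overline{\lambda^\flat}$.
The unitary circuit, with its ancillas, is then within $O(\varepsilon^{1/4})$.
Let $\op C$ be its inverse.

Finally, $\op F\ket g$ has weight $\Pl(\lambda)$ in the block of $\lambda$ and is maximally entangled there.
Its weight outside the good subspace is therefore at most
\[
  2\sum_\lambda\Pl(\lambda)\big(1-\dim\lambda^\flat/d_\lambda\big)=O(\sqrt\varepsilon),
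\]
for every $g$.
Replacing $\varepsilon$ by a small multiple of $\varepsilon^4$ completes the proof.
\end{proof}

\section{The connection to the Clifford group and the Theta correspondence}\label{sec:clifford}

As in \cite{MG}, the Clifford operators represent the \emph{Jacobi group} $J_n=\mathrm{Heis}(V)\rtimes G_n$.
Modulo phases, they form the group $V\rtimes G_n$.

\begin{corollary}\label{cor:clifford}
The Fourier transforms over $J_n$ and $V\rtimes G_n$ have circuits of size $2^{(\log(n/\varepsilon))^{O(1)}}$ with error at most $\varepsilon$ on every group element.
\end{corollary}

\begin{proof}
We use the little group method; see \cite{BPSGO} for a general circuit formulation.
Fourier transform the center of $\mathrm{Heis}(V)$.
The irreps with a given non-trivial central character are the tensor products of one Clifford representation with the $\lambda\in\Irr G_n$.
On this branch, map $\ket{v,g}$ to the normalized Clifford operator of $(v,g)$, viewed as a vector, tensored with $\ket g$.
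This map is unitary and has polynomial size.
Then apply $\op C$ to $\ket g$.

The trivial central character leads to $V\rtimes G_n$.
Fourier transform $V$.
On the trivial character of $V$, apply $\op C$.
The other characters form one orbit, with stabilizer $J_{n-1}$ and coset representatives $g_x$.
On them, the transform of $\ket{v,g}$ is
\[
  q^{-n}\sum_{x\neq1}(gx)(v)\,\ket{gx}\ket x\otimes\op F_{J_{n-1}}\ket{g_{gx}^{-1}\,g\,g_x}.
\]
This is a change of variables followed by one transform over $J_{n-1}$.
So the sizes add over the $n$ levels.
The errors do not, since they occur on orthogonal branches, each of which feeds a single group element to $\op C$.
\end{proof}

Write $\mu^{\otimes t}=\bigoplus_\lambda\lambda\otimes\Theta(\lambda)$, where the orthogonal group acts on the multiplicity spaces $\Theta(\lambda)$.

\begin{corollary}\label{cor:theta}
Let $t\geq2n$.
A circuit of size $t\cdot2^{(\log(n/\varepsilon))^{O(1)}}$ implements the isometry
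\[
  v\otimes w\mapsto\ket\lambda\otimes v\otimes(\Phi_\lambda\otimes w),\qquad v\in\lambda,\ w\in\Theta(\lambda),
\]
with mean squared error at most $\varepsilon$ over any orthonormal basis of $\mu^{\otimes t}$.
On the right, $v$ is held in a register $\CC^{d_\lambda}$, and $\Phi_\lambda\otimes w\in\CC^{d_\lambda}\otimes\mu^{\otimes t}$.
\end{corollary}

\begin{proof}
The isometry is $(\op F\otimes1)\op P$.
On a maximally mixed input, the register $\CC[G]$ is maximally mixed within each block, with weight $p(\lambda)=d_\lambda\dim\Theta(\lambda)/q^{nt}$.
Since $|\tr\mu(g)|^2=|\ker(g-1)|$ \cite{Ger},
\[
  \sum_\lambda\frac{p(\lambda)^2}{\Pl(\lambda)}=\sum_gq^{-t\rank(g-1)}.
\]
An element $g$ with $\rank(g-1)=j$ is determined by the range of $g-1$ and a bilinear form on it whose antisymmetric part is prescribed (its Wall form).
There are thus $O(q^{2nj-j(j-1)/2})$ such elements, and the sum is $O(1)$.
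By Cauchy--Schwarz, the weight outside the good subspace of the Main Theorem is $O(\sqrt\varepsilon)$.
Rescale $\varepsilon$.
\end{proof}

\section{Summary and Outlook}

We have lowered the cost of the Fourier transform over $\Sp_{2n}(\FF_q)$ and the Clifford group from exponential to quasi-polynomial, for every fixed odd $q$ and with a small error on each group element.
The saving comes from Lemma~\ref{lem:halving}, which replaces a chain of $n$ subgroups by a recursion of depth $\log n$.

Four problems remain open.
The first is polynomial size; we have made no attempt to optimize the exponent.
The second is an operator norm bound on all of $\CC[G]$.
It would require handling irreps of very small Plancherel measure, including those of the stable range $t\leq n$ studied in \cite{GH,MG}.
The third is a transform over the orthogonal groups, which would supply bases for the spaces $\Theta(\lambda)$.
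The last is characteristic two, where $\mu$ is no longer a representation of the symplectic group.

\appendix
\section{Deferred Proofs}

\subsection{Most irreps are $s$-generic}\label{app:most}

We prove Lemma~\ref{lem:most}, and may assume $r,s\geq1$.
Let $e_1,\dots,e_r$ be the basis of $Y$, let $Y_{(i)}$ be the span of the first $i$ vectors, and let $\langle\cdot,\cdot\rangle$ be the symplectic form.
Order the basis of $V$ as $e_1,\dots,e_r,V_0,e_r^*,\dots,e_1^*$, with $V_0$ as one block.
Let $\mathcal J$ be the algebra of strictly block upper triangular matrices whose $(e_r,V_0)$ and $(V_0,e_r^*)$ blocks vanish.
Put $K=G\cap(1+\mathcal J)$.
By (O3) and the Stone--von Neumann theorem, $\lambda$ is $s$-generic if and only if $\lambda^{K,\psi_K}\neq0$.
Here
\[
  \psi_K(1+X)=\omega(\alpha(X)),\qquad\alpha(X)=\sum_{i<r}X_{i,i+1}+cX_{r,r^*},
\]
for a constant $c\neq0$.
Note that $\alpha$ vanishes on $\mathcal J^2$.

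Set $x(\lambda)=|K|\dim\lambda^{K,\psi_K}/d_\lambda$.
Column orthogonality gives $\Ex_{\Pl}x=1$ and
\begin{equation}\label{eq:second}
  \Sigma:=\Ex_{\Pl}x^2=\sum_{u,u'\in K}\overline{\psi_K(u)}\,\psi_K(u')\Pr_g[gug^{-1}=u'].
\end{equation}
By Chebyshev's inequality, it suffices to show $\Sigma\leq1+n^{O(1)}q^{-s}$.

\emph{Passing to the Lie algebra.}
The Cayley transform $X\mapsto(1+X/2)(1-X/2)^{-1}$ maps $\mathfrak k=\mathcal J\cap\mathfrak{sp}(V)$ bijectively onto $K$.
It respects conjugacy and carries $\omega\circ\alpha$ to $\psi_K$.
Let $Z\in\mathfrak{sp}(V)$ be uniformly random, and put
\[
  y(Z)=|\mathfrak k|\,\Pr_g\big[\tr(Xg^{-1}Zg)=\alpha(X)\text{ for all }X\in\mathfrak k\big].
\]
Expanding in additive characters shows that $\Ex y=1$ and that $\Ex y^2$ is the sum in Eq.~\eqref{eq:second}.

Identify $\mathfrak{sp}(V)$ with $\mathrm{Sym}^2V$.
Then $\mathfrak k$ is spanned by $e_r\cdot e_r$ and the spaces $e_i\cdot Y_{(i)}^\perp$ with $i<r$.
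For $g=1$, the condition says that $2Ze_i\in e_{i+1}+Y_{(i)}$ for $i<r$, and that $\langle e_r,Ze_r\rangle$ has a prescribed non-zero value.
Call a vector $v$ \emph{good} for $Z$ if $\langle Z^{i-1}v,Z^iv\rangle$ vanishes for $i<r$ and has the corresponding non-zero value for $i=r$.
If $g$ satisfies the condition, then $ge_1$ is good.
Conversely, if $v$ is good, then $v,Zv,\dots,Z^{2r-1}v$ have an invertible anti-triangular Gram matrix.
By Witt's theorem, the number of admissible $g$ with $ge_1=v$ is then a constant.
Thus $y=z/\Ex z$, where $z(Z)=q^r\Pr_v[v\text{ good}]$.
For any function $F$ of $Z$, we get $\Ex[yF]=\Ex[F\mid\text{good}]$, with $(Z,v)$ uniformly random.
Choosing $v,Zv,\dots$ one at a time gives $\Ex z=\prod_{i=0}^{r-1}(1-q^{2i-2n})$.
Hence
\[
  \Sigma=\big(1+O(q^{-2s})\big)\Ex[z\mid\text{good}].
\]

\emph{A pointwise bound.}
Write $\det(t-Z)=Q(t^2)$, and let $\tau(Q)$ be the number of monic divisors of $Q$.
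Let $w$ be the codimension of the $Z$-cyclic subspace generated by $v$.
Expanding the $r$ conditions in characters gives Gauss sums, so
\[
  z(Z)\leq1+q^{-n}\sum_p|\ker Zp(Z^2)|^{1/2},
\]
where $p$ runs over the non-zero polynomials of degree below $r$.
The kernel has dimension at most $w+1+2\deg\gcd(p,Q)$.
Also $\sum_pq^{\deg\gcd(p,Q)}\leq q^r\tau(Q)$.
Therefore
\begin{equation}\label{eq:pointwise}
  z(Z)\leq1+q^{1/2-s}\,\tau(Q)\,q^{w/2}.
\end{equation}

\emph{The moments of $w$.}
Condition on a good $v$ and on $Zv,\dots,Z^{2r-1}v$.
Let $V'$ be the orthogonal complement of these vectors, so that $\dim V'=2s$.
The symmetric form $\langle\cdot,Z\cdot\rangle$ is still uniformly random on $V'\oplus\FF_qZ^{2r-1}v$.
The orthogonal complement of the cyclic subspace is a $Z$-invariant subspace of $V'$ of dimension $w$.
There are $O(q^{j(2s-j)-\binom a2})$ subspaces $S\subset V'$ of dimension $j$ with a radical of dimension $a$.
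If $S$ is invariant, the form vanishes on $S\times\big((S^\perp\cap V')\oplus\FF_qZ^{2r-1}v\big)$.
These are $j(2s-j+1)-\binom a2$ independent conditions.
So $\Pr[w=j\mid\text{good}]=O((j+1)q^{-j})$, and $\Ex[q^{3w/4}\mid\text{good}]=O(1)$.

\emph{The moments of $\tau$.}
The polynomial $Q$ determines the class of the semisimple part of $Z$.
The centralizer $C$ of that part has $q^{\dim C-n}$ nilpotent elements in its Lie algebra \cite{Spr}.
Moreover,
\[
  |C|\geq q^{\dim C}\prod_{p\mid Q}\prod_{i\geq1}(1-q^{-i\deg p})\geq q^{\dim C}n^{-O(1)},
\]
since there are at most $q^d/d$ primes $p$ of degree $d$.
Each $Q$ thus has probability at most $n^{O(1)}q^{-n}$.
The number $\tau(Q)^6$ is at most the number of ordered factorizations of $Q$ into $64$ monic factors, whose mean over all monic $Q$ is $\binom{n+63}{63}$.
So $\Ex\tau^6\leq n^{O(1)}$, and $\Ex[\tau^3\mid\text{good}]=\Ex[y\tau^3]\leq n^{O(1)}\Sigma^{1/2}$.

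H\"older's inequality, applied to Eq.~\eqref{eq:pointwise}, now gives
\[
  \Sigma\leq\big(1+O(q^{-2s})\big)\big(1+n^{O(1)}q^{-s}\,\Sigma^{1/6}\big).
\]
The lemma is vacuous unless $n^{O(1)}q^{-s}\leq1$.
In that case we first get $\Sigma=O(1)$, and then the required bound.\qed

\subsection{Typical irreps and their character states}\label{app:labels}

We have $|\Gamma|\leq n^{O(\kappa)}$.
An element or character of $T$ has a free $\Gamma$-orbit unless one component has a short orbit or two components are equivalent.
So the exceptions form a fraction at most $n^{O(1)}q^{-\ell'/2}$.

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
By Lusztig's Jordan decomposition, the number $a(Q)$ of irreps with $Q_\lambda=Q$ is multiplicative in $Q$.
It satisfies $a(p^j)\leq e^{O(\sqrt j)}$, and $a(p)=1$ for all primes other than $x\pm2$.
The Euler product of $a^2$ is therefore the zeta function of $\FF_q[x]$ times a series of radius at least $q^{-1/2}$.
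Hence $\sum_{\deg Q=n}a(Q)^2=O(q^n)$.

A random monic $Q$ has on average $n+1$ divisors.
So it has more than $\kappa$ distinct prime factors with probability at most $(n+1)2^{-\kappa}$.
It has a forbidden prime power factor with probability $O(q^{-\ell/2})$.
By Eq.~\eqref{eq:degree}, each irrep has measure $O(n^2q^{-n})$.
Cauchy--Schwarz now gives the first claim.

For the third claim, consider an element whose semisimple part is conjugate into $G_s$.
If a conjugate of the semisimple part lies in $T\times G_{m_0}$, its $T$-component is trivial, because a non-trivial element of $T_d^\pm$ moves $2d>2s$ dimensions.
By the character formula for $R_L^G$, the value of $\chi_\lambda$ on the element does not depend on $\theta$.
These values determine the character of $\Wh_1(\lambda)$.

For the second claim, use the threshold $\ell'=\ell$.
The degree formula for Eq.~\eqref{eq:label} gives $d_\lambda\geq q^{m^2-O(\kappa^2\ell^2)}$.
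Taking $\ell$ to be at least a large multiple of $\log n$, at least half of the characters of $T$ have free orbits.
So at least $|T|/2|\Gamma|$ irreps share the shape of $\lambda$.
Together they have Plancherel measure at least $q^{-O(\kappa^2\ell^2)}$.
Their characters agree on unipotent elements, and hence on the group $K$ of Appendix~\ref{app:most}.
Thus either all or none of them are $s$-generic.
If $s$ is a large multiple of $\kappa^2\ell^2$, Lemma~\ref{lem:most} excludes the second alternative.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:states}]
We use two standard facts \cite[Chs.~12--13]{DM}.
Lusztig restriction ${}^*R_L^G$ respects Lusztig series.
Also, $\chi(g)={}^*R_L^G\chi(g)$ whenever the centralizer of the semisimple part of $g$ lies in $L$.

Let $L=T\times G_{m_0}$, and let $\theta'\otimes\lambda'$ occur in ${}^*R_L^G\lambda$.
Each component of $\theta'$ contributes to $Q_\lambda$ a prime power of degree above $\ell'$.
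This must be one of the simple large factors, so $\theta'\in\Gamma\theta$.
Uniqueness in Eq.~\eqref{eq:label} then gives
\[
  {}^*R_L^G\lambda=\pm\sum_{\gamma\in\Gamma}\gamma\theta\otimes\lambda_0.
\]

Call $g_0\in G_{m_0}$ \emph{small} if $z+z^{-1}$ has degree at most $\ell'$ over $\FF_q$ for each of its eigenvalues $z$.
The character of $\lambda_0$ is supported on small elements.
Indeed, for any other element the centralizer of the semisimple part lies in a Levi subgroup with a linear or unitary factor over $\FF_{q^d}$, where $d>\ell'$.
Every irrep of that factor contributes a prime power of degree at least $d$, and $Q_{\lambda_0}$ has no such divisor.

Let $t\in T$ have a free orbit, and let $g_0$ be small.
The centralizer of $(t,g_0)$ is $T\times C(g_0)$, and
\[
  \chi_\lambda(t,g_0)=\pm\sum_\gamma\theta(\gamma t)\,\chi_{\lambda_0}(g_0).
\]
The class of $(t,g_0)$ determines, and is determined by, $T$, $\Gamma t$ and the class of $g_0$.

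The circuit proceeds as follows.
Convert $\Gamma\theta$ into the uniform superposition over the orbit, and apply the Fourier transform of $T$.
Convert $\lambda_0$ into $\pm\ket{\chi_{\lambda_0}}$ by brute force.
The state is now
\[
  \pm(|\Gamma||T|)^{-1/2}\sum_{t,\gamma}\overline{\theta(\gamma t)}\,\ket t\otimes\ket{\chi_{\lambda_0}}.
\]
Reject those $t$ whose orbit is not free.
They carry weight at most $|\Gamma|\,n^{O(1)}q^{-\ell'/2}$.
Convert the superposition over $\Gamma t$ and the class state of $g_0$ into the class state of $(t,g_0)$, and erase the data describing the class.
By the formulas above, the result is the orthogonal projection of $\ket{\chi_\lambda}$ onto these classes.
Its squared norm is $1-n^{O(\kappa)}q^{-\ell'/2}$, which proves the error bound.

The transform of $T$ uses discrete logarithms \cite{Sho}, with exponentially small error.
Conjugating elements are found on each primary component separately.
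On the small part we search exhaustively.
On a component of type $T_d^+$ we use a cyclic vector and its dual basis.
On one of type $T_d^-$ we solve a norm equation in $\FF_{q^{2d}}/\FF_{q^d}$, which takes one square root, given an element of non-square norm.

For cuspidal irreps of $\GL_m$, use brute force if $m\leq\ell'$.
Otherwise use the same circuit, with $T=\FF_{q^m}^\times$, its Galois group as $\Gamma$, and the character formula of Sec.~\ref{sec:cuspidal}.
\end{proof}

\subsection{Multiplicity one}\label{app:one}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $\lambda$ be cuspidal.
We first show that $\lambda\otimes\mu$ is multiplicity-free.
Let $\mathcal G$ be $\Sp_{2n}$ over a $p$-adic field with residue field $\FF_q$, and let $\mathcal K$ be its group of integral points.
Sun's theorem \cite[Thm.~B]{Sun} states that
\[
  \dim\Hom_{\mathcal G}(\Pi\otimes\Pi'\otimes\tilde\mu,\CC)\leq1.
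\]
Here $\tilde\mu$ is an oscillator representation, $\Pi$ is any irreducible smooth representation of $\mathcal G$, and $\Pi'$ is any genuine irreducible smooth representation of the metaplectic cover.

The cover splits over $\mathcal K$, and for a suitable additive character, $\tilde\mu|_{\mathcal K}$ contains the inflation of $\mu$ \cite{MVW}.
The compact induction $\Pi$ of $\lambda$ from $\mathcal K$ is irreducible \cite[Prop.~6.6]{MP}.
Given $\sigma\in\Irr G_n$, let $\Pi'$ be an irreducible quotient of the genuine compact induction of $\bar\sigma$.
Then $\Pi'|_{\mathcal K}$ contains $\bar\sigma$.
By Frobenius reciprocity and complete reducibility under $\mathcal K$, the space $\Hom_{G_n}(\lambda\otimes\bar\sigma\otimes\mu,\CC)$ embeds into the space above.

Now $(\lambda\otimes\mu)^N$ contains $\varrho_{r,1}\otimes\Wh_1(\lambda)$, and hence $\pi\otimes\Wh_1(\lambda)$ for any $\pi\in\Cusp_r$.
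So the multiplicity of $\sigma_0$ in $\Wh_1(\lambda)$ is at most that of the irrep $\Ind(\pi\otimes\sigma_0)$ in $\lambda\otimes\mu$.
This proves the first part.

For the second part, write the cuspidal support of $\lambda$ as $\tau_1\otimes\dots\otimes\tau_j\otimes\lambda_c$, with $j\geq1$.
Its relative Weyl group is a product of symmetric and hyperoctahedral groups.
Passing to the Levi subgroup that splits off $\tau=\tau_1$ lowers the degree of one of these factors by one.
Such restrictions are multiplicity-free.
By the Howlett--Lehrer comparison theorem \cite[Thm.~3.2.7]{GM}, they give the multiplicities of $\lambda$ in the representations $\Ind(\tau\otimes\lambda')$ of this series.
\end{proof}

\end{document}
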